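\documentclass[10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\nab}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\dz}{\,\mathrm{d}z}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\wt}{\widehat{\theta}}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\title{\textbf{Nonlinear Tearing Instability of Ideally Stable Current-Vortex Sheets in the Vanishing Resistivity Limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
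\maketitle
\setcounter{tocdepth}{1}

\begin{abstract}
Planar current-vortex sheets that satisfy the Syrovatski\u{\i} condition are stable in ideal incompressible magnetohydrodynamics (MHD). We prove that this stability is lost in the vanishing resistivity limit. For every such sheet, with viscosity equal to the resistivity $\eta$, the diffusive layer that replaces the sheet is nonlinearly unstable. Perturbations of size $\eta^M$ in $C^m$, with $M$ and $m$ arbitrary, produce magnetic islands and a normal magnetic field of order one within a time $O(\eta|\log\eta|^6)$. No forcing is used. More precisely, at Lundquist number $S$ and at a wavelength comparable to the thickness of the layer, a seed of relative size $\exp(-cS^{1/3})$ reaches order one within one diffusion time, while a seed of size $\exp(-CS^{1/3})$ does not. This is the scaling predicted by the formal theory of the viscous tearing mode. The proof combines an indefinite energy-Casimir functional with a lower bound for the dissipation caused by reconnected flux. The bound remains valid after the growth has ceased to be exponential.
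\end{abstract}

\tableofcontents

\section{Introduction}
An incompressible conducting fluid of unit density, with viscosity $\nu$ and resistivity $\eta$, obeys
\begin{equation}\label{MHD}
\begin{cases}
\p_tu+u\cdot\nab u-B\cdot\nab B+\nab Q=\nu\Delta u,\\
\p_tB+u\cdot\nab B-B\cdot\nab u=\eta\Delta B,\\
\nab\cdot u=\nab\cdot B=0.
\end{cases}
\end{equation}
Here $u$ is the velocity, $B$ the magnetic field and $Q$ the total pressure, and the space variable ranges over $\R^3$. The case $\nu=\eta=0$ is ideal MHD.

\subsection{Mathematical formulation of current-vortex sheets}
A \textit{planar current-vortex sheet} is a solution of ideal MHD that equals a constant state $(u^\pm,B^\pm)$ in each half-space $\pm x_3>0$, with $u_3^\pm=B_3^\pm=0$. We write $\jump{f}=f^+-f^-$ and $f^{\rm av}=\frac12(f^++f^-)$. We call the sheet \textit{ideally stable} if it satisfies the strict Syrovatski\u{\i} condition
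\begin{equation}\label{syrov}
|B^+\times\jump{u}|^2+|B^-\times\jump{u}|^2<2|B^+\times B^-|^2 .
\end{equation}
For $\nu,\eta>0$, the same initial state gives rise to the \textit{diffusive layer}
\begin{equation}\label{layer}
u^\eta=u^{\rm av}+\frac{\jump{u}}2\erf\Big(\frac{x_3}{2\sqrt{\nu t}}\Big),\qquad
B^\eta=B^{\rm av}+\frac{\jump{B}}2\erf\Big(\frac{x_3}{2\sqrt{\eta t}}\Big).
\end{equation}
This is an exact solution of \eqref{MHD}, and it converges to the sheet as $\nu,\eta\to0$. We study its stability under the following assumption: there is a horizontal unit vector $e$ such that
\begin{equation}\label{hyp}
\beta:=B^+\cdot e=-B^-\cdot e>0,\qquad \alpha:=\frac{\jump{u}\cdot e}{2\beta}\in(-1,1),\qquad \nu=P\eta,\quad P>0,\quad \alpha(P-1)=0 .
\end{equation}

\begin{rmk}[Every ideally stable sheet is covered]\label{rmk all}
Suppose that \eqref{syrov} holds and $\nu=\eta$. Then $B^+$ and $B^-$ are linearly independent. Choose $e\perp B^{\rm av}$ with $B^+\cdot e>0$, and write $\jump{u}=a_+B^++a_-B^-$. Condition \eqref{syrov} says that $a_+^2+a_-^2<2$. Since $\alpha=\frac12(a_+-a_-)$, we get $\alpha^2<1$, so \eqref{hyp} holds. If $\jump{u}\cdot e=0$, then any magnetic Prandtl number $P$ is allowed.
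\end{rmk}

\subsection{Reformulation at the scale of the layer}\label{sect scale}
Rotate the coordinates so that $e=e_1$. We perturb the layer at a time $t_0>0$. Its thickness and its Lundquist number at that time are
\[
\delta:=\sqrt{\eta t_0},\qquad S:=\frac{\beta\delta}{\eta}=\beta\sqrt{\frac{t_0}{\eta}},\qquad\text{and we set}\quad \eps:=\frac1S,\quad \mu:=1-\alpha^2 .
\]
We consider solutions that do not depend on $x_2$. Their first and third components solve the two-dimensional MHD equations. The second components then solve a linear parabolic system and do not act back on the others. Introduce
\[
x=\frac{x_1-u_1^{\rm av}(t-t_0)}{\delta},\qquad z=\frac{x_3}{\delta},\qquad s=\frac{\beta(t-t_0)}{\delta},\qquad \tau=\frac t{t_0}=1+\eps s,
\]
and write $(B_1,B_3)=\beta\nab^\perp\psi$ and $(u_1-u_1^{\rm av},u_3)=\beta(v+\alpha\nab^\perp\psi)$, where $\nab^\perp=(\p_z,-\p_x)$. Subtracting $\alpha$ times the induction equation from the momentum equation and using $\alpha(P-1)=0$, we obtain
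\begin{equation}\label{sys}
\begin{cases}
\p_sv+(v+2\alpha\nab^\perp\psi)\cdot\nab v-\mu(\nab^\perp\psi\cdot\nab)\nab^\perp\psi+\nab q=\eps P\Delta v,\qquad \nab\cdot v=0,\\
\p_s\psi+v\cdot\nab\psi=\eps\Delta\psi .
\end{cases}
\end{equation}
The layer \eqref{layer} becomes $v=0$, $\psi=\psi_0$, where
\[
\psi_0(\tau,z)=\sqrt\tau\,\Psi(z/\sqrt\tau),\qquad \Psi(z)=z\erf(z/2)+\tfrac2{\sqrt\pi}e^{-z^2/4}.
\]
We put
\[
\theta:=\psi-\psi_0,\qquad b:=\p_z\psi_0=\erf\Big(\frac z{2\sqrt\tau}\Big),\qquad V:=-\frac{b''}{b}=\frac1\tau V_1\Big(\frac z{\sqrt\tau}\Big),\qquad V_1(z)=\frac{ze^{-z^2/4}}{2\sqrt\pi\erf(z/2)} .
\]
The potential $V_1$ is smooth, even and positive, and it has Gaussian decay. Hence $-\p_z^2-V_1$ has a lowest eigenvalue $-\lambda<0$ in $L^2(\R)$, with an even eigenfunction. We fix the wave number $k:=\sqrt{\lambda/3}$ and an even real function $f_*\in C_c^\infty(\R)$ such that
\begin{equation}\label{fstar}
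\int_\R|f_*'|^2+(k^2-V_1)f_*^2\dz<0 .
\end{equation}
The domain is $\Om=(\R/\frac{2\pi}k\mathbb Z)\times\R$. For an amplitude $a>0$ we take the data
\begin{equation}\label{data}
v=0,\qquad \theta=a f_*(z)\cos kx\qquad\text{at }s=0,
\end{equation}
and we leave $u_2$ and $B_2$ unperturbed at that time. The perturbation solves the two-dimensional viscous resistive MHD equations, with additional linear terms whose coefficients are smooth and bounded. The classical energy method \cite{ST} therefore gives a unique global solution, with $(v,\theta)\in C^1([0,\infty);H^j(\Om))$ for every $j$. By uniqueness, $\theta(s,-x,-z)=\theta(s,x,z)$.

We measure the perturbation by
\[
\mathcal E:=\|v+\alpha\nab^\perp\theta\|_{L^2(\Om)}^2+\|\nab\theta\|_{L^2(\Om)}^2,\qquad
\Phi:=\max_x\mathfrak m-\min_x\mathfrak m,\quad\text{where }\mathfrak m(x):=\min_z\psi(x,z).
\]
Up to a factor $2$, $\mathcal E$ is the energy per period of the in-plane perturbation, in units of $\beta^2\delta^2$. The quantity $\Phi$ is a lower bound for the flux contained in \textit{magnetic islands}, in units of $\beta\delta$. Indeed, for $\min\mathfrak m<y<\max\mathfrak m$ the set $\{\psi<y\}$ is nonempty and avoids a vertical line in each period. Its components in $\R^2$ are thus bounded, and for almost every $y$ their boundaries are closed field lines of $(B_1,B_3)$. For the layer itself, $\Phi=0$ and $B_3=0$. For the data \eqref{data}, $\mathcal E=O(a^2)$ and $\Phi=O(a)$.

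\subsection{History and background}
\subsubsection{An overview of previous results}
Condition \eqref{syrov} goes back to Syrovatski\u{\i} \cite{Syr}. Nonlinear a priori estimates under a stronger condition are due to Coulombel-Morando-Secchi-Trebeschi \cite{CMST}. Local well-posedness under \eqref{syrov} was proved by Sun-Wang-Zhang \cite{SWZ}; see also Liu-Xin \cite{LX}. Compressible sheets were constructed by Chen-Wang \cite{CW} and Trakhinin \cite{Tra}. Zhang \cite{Z1} constructed compressible sheets with surface tension and justified their incompressible limit. In \cite{Z2} he also let the surface tension tend to zero, under Trakhinin's stability condition. For suitably prepared data, the stabilizing effect of the magnetic field is thus robust under two singular perturbations, compressibility and capillarity.

Dissipation is a third singular perturbation, and it changes the structure of the sheet. For boundary layers at a wall in two dimensions, Liu-Xie-Yang \cite{LXY} justified the Prandtl expansion when the tangential magnetic field does not vanish. In three dimensions, however, \eqref{syrov} forces $B$ to turn across the layer, so some horizontal component of $B$ vanishes inside it. It is also known that a smooth transition between two states can be ideally unstable although the discontinuity is stable \cite{GGFB}. Linear ill-posedness of the three-dimensional MHD boundary layer equations, near a degenerate zero of the field, is proved in \cite{ZW}.

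Plasma physics predicts that a sign change of the field makes a resistive layer \textit{tear}. The formal linear theory is due to Furth-Killeen-Rosenbluth \cite{FKR}. With viscosity comparable to resistivity, the predicted growth rate at wavelengths of order $\delta$ is $(\beta/\delta)S^{-2/3}$ \cite{Por}; for the effect of a shear flow see \cite{CM}. Rutherford \cite{Rut} predicted that exponential growth ends at a small amplitude and is followed by algebraic growth. The disruption of thin or evolving sheets by this mechanism is central to the modern theory of magnetic reconnection \cite{LSC,UL}. These works rely on formal asymptotics or on computation. Barston \cite{Bar} and Tasso \cite{Tas} obtained energy principles for the linear problem around steady resistive states. Solutions whose magnetic topology changes, by a different mechanism, were constructed by Caro-Ciampa-Luc\`a \cite{CCL}.

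For the Navier-Stokes equations, the nonlinear instability of viscous layers was proved by Grenier \cite{Gre} and, up to order one in $L^\infty$, by Grenier-Nguyen \cite{GN}. Their method builds an expansion in powers of an exponentially growing mode. For the tearing mode, Rutherford's analysis indicates that such an expansion breaks down at an amplitude that tends to zero as $S\to\infty$.

\subsubsection{Our goals}
We ask whether an ideally stable sheet remains stable when a small dissipation is added, and we show that it does not. To our knowledge, this is the first proof that the tearing instability reaches order one in the unforced MHD equations. It is also the first proof known to us of the predicted growth rate in that setting.

\subsection{Main results}
The constants in the two theorems depend only on $\alpha$ and $P$.

\subsubsection{Main result 1: Tearing at order one, and the sharp size of the seed}
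\begin{thm}[\textbf{Nonlinear tearing instability}]\label{thm inst}
Assume \eqref{hyp}. There exist $c_*>0$ and $S_*\ge1$ with the following property. If $S\ge S_*$ and
\[
\exp(-c_*S^{1/3})\le a\le c_*,
\]
then the solution of \eqref{MHD} with the data \eqref{data} satisfies, at some time $t_*\in[t_0,2t_0]$,
\begin{equation}\label{concl}
\sup_{x_1}|B_3(t_*,x_1,0)|\ge c_*\beta,\qquad \mathcal E(t_*)\ge c_*,\qquad \Phi(t_*)\ge c_* .
\end{equation}
\end{thm}

\begin{thm}[\textbf{Sharpness of the exponent}]\label{thm sharp}
Assume \eqref{hyp}. There exist $C_*$ and $S_*$ such that, if $S\ge S_*$ and $a\le\exp(-C_*S^{1/3})$, then the solution with the data \eqref{data} satisfies $\mathcal E(t)\le a$ for all $t\in[t_0,2t_0]$.
\end{thm}

An amplification by $\exp(cS^{1/3})$ over the diffusion time $t_0=S\delta/\beta$ corresponds to the growth rate $c(\beta/\delta)S^{-2/3}$. The two theorems therefore confirm the predicted rate from below and from above.

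\subsubsection{Main result 2: The vanishing resistivity limit}
\begin{cor}[\textbf{Instantaneous instability of every ideally stable sheet}]\label{cor main}
Assume \eqref{syrov} and $\nu=\eta$. There is $c>0$, depending only on the sheet, with the following property. Let $m,M\ge1$ be integers. For all sufficiently small $\eta$ there are times $0<t_0\le t_*\le C_{m,M}\,\eta|\log\eta|^6$ and a smooth solution $(u,B)$ of \eqref{MHD} on $[t_0,\infty)$ such that
\[
\|(u-u^\eta,B-B^\eta)(t_0)\|_{C^m(\R^3)}\le\eta^M,\qquad \|(B-B^\eta)(t_*)\|_{L^\infty(\R^3)}\ge c,\qquad \Phi(t_*)\ge c .
\]
The solution is $2\pi$-periodic in $x_1$ and independent of $x_2$.
\end{cor}

After a translation in time, these solutions have smooth initial data that converge to the ideal sheet in $L^p_{\rm loc}$ for every $p<\infty$. The data agree with the exact layer profile up to $O(\eta^M)$, and yet the layer expansion fails at leading order after a time that tends to zero. One may also keep $t_0$ fixed in Theorem \ref{thm inst}. A seed of size $\exp(-c\eta^{-1/6})$ then suffices.

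\begin{rmk}[What is not proved]
The perturbation is applied to the layer at the time $t_0>0$, and not to the discontinuous data. The results do not exclude convergence to the ideal sheet in $L^2_{\rm loc}$, because the islands that we obtain live at the scale $\delta$. Theorem \ref{thm sharp} concerns the wavelength fixed above; much longer waves are expected to grow faster \cite{LSC}. We do not treat compressible flows, nor the case in which both $\alpha\ne0$ and $\nu\ne\eta$.
\end{rmk}

\noindent\textbf{List of Notations.} From now on $t$ denotes the scaled time $s$, so that $0\le t\le1/\eps$ and $\tau=1+\eps t\in[1,2]$. We assume $\eps\le1$.
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$ norm on $\Om$, or on $\R$ for functions of $z$. A prime on a function of $z$ denotes $\p_z$.
\item $f=\sum_nf_n(z)e^{inkx}$ is the Fourier expansion of $f$. We write $\bar f:=f_0$ and $\widehat f:=f_1$. The mean $\bar\theta$ is even in $z$.
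\item The size of the perturbation, its dissipation and the \textit{reconnected flux} are
\[
N:=\|v\|^2+\|\nab\theta\|^2+\bar\theta(0)^2,\qquad D:=\|\nab v\|^2+\|\Delta\theta\|^2,\qquad \Pi:=\wt(0).
\]
Note that $|\Pi|^2\lesssim\|\nab\theta\|^2\le\mathcal E\lesssim N$.
\item The positive constants $c$, $C$ and those implied by $\lesssim$ depend only on $\alpha$ and $P$.
\end{itemize}

\section{Strategy of the proof}
\subsection{A functional that only reconnection can make negative}
We combine the energy, the cross helicity and the Casimirs $\int G(\psi)$ into a functional $H$. The ideal terms of \eqref{sys} conserve it exactly, and the layer is a critical point. This is the energy-Casimir construction of \cite{HMRW}, with $G$ now depending on time. Near the layer we prove
\[
cN\le H+C|\Pi|^2,\qquad \ddt H\le-c\eps D+C\eps N .
\]
The first inequality expresses ideal stability, since the linearized ideal flow conserves $\Pi$. Still, $H$ takes negative values when $\Pi\neq0$. In the spirit of Chetaev's theorem on instability caused by dissipation (see \cite{BKMR}, and \cite{Bar,Tas} for linear MHD), we show that $H$ keeps decreasing once it is negative. The obstacle is the term $C\eps N$. It comes from the diffusion of the layer and has the same order as the dissipation. We must therefore show that $D\gg N$ on average.

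\subsection{Reconnected flux needs a thin current layer}
The flux $\Pi$ varies slowly. On average in time, the Lorentz force must then be nearly in balance. This confines the current that sustains $\Pi$ to a strip $|z|\lesssim\ell$ around the zero of $b$. A current in such a strip can sustain the flux $\Pi$ only if $D\gtrsim|\Pi|^2/\ell$. We prove this with explicit test functions, for
\[
\ell=\max\{\eps^{1/3},N^{1/8}\}.
\]
The first entry is the width of the viscous resistive sublayer. The second accounts for the nonlinear terms.

\subsection{Passing the end of the exponential phase}
For $y=-H$, these estimates give a discrete version of
\[
\frac{\mathrm dy}{\mathrm d\tau}\gtrsim\min\{\eps^{-1/3}y,\ y^{7/8}\}.
\]
The first regime is exponential growth at the predicted rate. The second is algebraic growth, as in \cite{Rut}, with an exponent that we do not optimize. Since $y^{-7/8}$ is integrable at zero, the algebraic phase takes a time that is bounded independently of $\eps$. This is why an amplitude of order one is reached.

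\section{The energy-Casimir functional}
\subsection{Definition}
Both $\Psi$ and $\Psi''$ are smooth functions of $z^2$, and $\mathrm d\Psi/\mathrm d(z^2)=\Psi'/(2z)>0$. Hence $\Psi''=g_1(\Psi)$ for a smooth function $g_1$ on $[\Psi(0),\infty)$. All its derivatives decay rapidly, because $\Psi''$ is a Gaussian and $\Psi'\to1$ at $+\infty$. Extend $g_1$ to a Schwartz function on $\R$, and set
\[
g(\tau,y):=\tau^{-1/2}g_1(y/\sqrt\tau),\qquad G(\tau,y):=-\int_y^\infty g(\tau,y')\,\mathrm dy' .
\]
We suppress the argument $\tau$, and primes on $g$ denote $\p_y$. Then
\begin{equation}\label{gid}
g(\psi_0)=b'=\p_\tau\psi_0,\qquad g'(\psi_0)=-V .
\end{equation}
With a constant $K>0$ to be fixed below, we define
\begin{gather*}
H:=\tfrac12\|v\|^2+\mu\mathcal P+K\mathcal C^2,\\
\mathcal P:=\int_\Om\tfrac12|\nab\theta|^2+G(\psi)-G(\psi_0)-g(\psi_0)\theta,\qquad \mathcal C:=\int_\Om g(\psi)-g(\psi_0).
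\end{gather*}
The last term of $H$ controls the mean $\bar\theta$. All Taylor remainders in this section are estimated by Lemma \ref{lem weight}. In particular, for $N\le1$,
\begin{equation}\label{expand}
H=\tfrac12\|v\|^2+\frac{\pi\mu}k\sum_{n\in\mathbb Z}Q_n(\theta_n)+K\Big(\int_\Om V\theta\Big)^2+O(N^{3/2}),\qquad
Q_n(f):=\int_\R|f'|^2+(n^2k^2-V)|f|^2\dz .
\end{equation}

\subsection{Coercivity up to the reconnected flux}
\begin{prop}\label{prop coer}
One can fix $K$ and $A_1\in(0,1]$ so that, whenever $N\le A_1^2$,
\begin{equation}\label{coer}
|H|\le C_1N,\qquad c_1N\le H+C_1|\Pi|^2 .
\end{equation}
\end{prop}
\begin{proof}
The first bound follows from \eqref{expand}. For the second, let $\mathcal X$ be the space of functions $f$ with $f'\in L^2(\R)$, normed by $(\|f'\|^2+|f(0)|^2)^{1/2}$. It embeds compactly in $L^2(V\dz)$. If $f\in\mathcal X$ and $f(0)=0$, integration by parts on each half-line gives
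\begin{equation}\label{ground}
Q_0(f)=\int_\R b^2\,|(f/b)'|^2\dz\ge0 .
\end{equation}
The boundary terms $|f|^2b'/b$ vanish at $0$ and at $\pm\infty$. We now treat the Fourier modes separately. All bounds are uniform in $\tau\in[1,2]$.

\textit{Step 1: $|n|\ge2$.} We have $-\p_z^2-V\ge-\lambda/\tau\ge-3k^2$, so $Q_n(f)\ge\frac14n^2k^2\|f\|^2$. Since $V$ is bounded, this gives $Q_n(f)\ge c(\|f'\|^2+n^2k^2\|f\|^2)$.

\textit{Step 2: $|n|=1$.} If $f(0)=0$, then $Q_1(f)\ge k^2\|f\|^2$ by \eqref{ground}, and hence $Q_1(f)\ge c\|f\|_{H^1}^2$. Applying this to $f-f(0)e^{-z^2}$, we obtain for every $f\in H^1$
\[
Q_1(f)\ge c\|f\|_{H^1}^2-C|f(0)|^2 .
\]

\textit{Step 3: $n=0$.} Let $\sigma$ be the minimum of $\|f'\|^2$ over the even real $f\in\mathcal X$ with $\int Vf=0$ and $\int Vf^2=1$. By scaling it does not depend on $\tau$, and by compactness it is attained. We claim that $\sigma>1$.

A minimizer satisfies $\int f'\phi'=\sigma\int Vf\phi$ for all $\phi\in\mathcal X$. Here the multiplier of the constraint $\int Vf=0$ vanishes, as one sees by taking $\phi=1$. Thus $-f''=\sigma Vf$. The function $f$ changes sign, and $f(0)\ne0$ because $f'(0)=0$. So $f$ has a zero $z_0>0$. The function $\phi=f\mathbf 1_{z>z_0}$ belongs to $\mathcal X$, is not identically zero, and vanishes near $0$. By \eqref{ground},
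\[
(\sigma-1)\int V\phi^2=Q_0(\phi)>0,
\]
which proves the claim. Subtracting from an even $f\in\mathcal X$ its mean with respect to $V\dz$, we find
\[
Q_0(f)\ge(1-\sigma^{-1})\|f'\|^2-C\Big(\int Vf\Big)^2,\qquad |f(0)|\lesssim\|f'\|+\Big|\int Vf\Big| .
\]

We apply Step 3 to $\bar\theta$ and fix $K$ large. By the three steps, the quadratic part of \eqref{expand} is at least $cN-C|\Pi|^2$. The cubic remainder is absorbed when $A_1$ is small.
\end{proof}

\subsection{The energy inequality}
\begin{prop}\label{prop energy}
As long as $N\le1$,
\begin{equation}\label{energy}
\ddt H\le-c_0\eps D+C_0\eps N .
\end{equation}
\end{prop}
\begin{proof}
Put $R:=\Delta\psi-g(\psi)=\Delta\theta-(g(\psi)-g(\psi_0))$, where we used \eqref{gid}. We have
\[
(\nab^\perp\psi\cdot\nab)\nab^\perp\psi=\tfrac12\nab(|\nab\psi|^2-1)-\Delta\psi\,\nab\psi=\nab\Big(\tfrac12(|\nab\psi|^2-1)-G(\psi)\Big)-R\nab\psi .
\]
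The function under the last gradient belongs to $H^1(\Om)$. Since $v+2\alpha\nab^\perp\psi$ is divergence-free, testing the first equation of \eqref{sys} with $v$ gives
\begin{equation}\label{kin}
\frac12\ddt\|v\|^2=-\eps P\|\nab v\|^2-\mu\int_\Om R\,v\cdot\nab\psi .
\end{equation}
Next, we differentiate $\mathcal P$:
\[
\ddt\mathcal P=-\int_\Om R\,\p_t\theta+\eps\int_\Om\big[g(\psi)-g(\psi_0)-g'(\psi_0)\theta\big]b'+\eps\int_\Om\big[G_\tau(\psi)-G_\tau(\psi_0)-g_\tau(\psi_0)\theta\big].
\]
The last two integrals are $O(N)$. Moreover $\p_t\theta=-v\cdot\nab\psi+\eps\Delta\theta$ and $\|R-\Delta\theta\|^2\lesssim N$. Therefore
\begin{equation}\label{pot}
\ddt\mathcal P\le\int_\Om R\,v\cdot\nab\psi-\frac\eps2\|\Delta\theta\|^2+C\eps N .
\end{equation}
The terms containing $v\cdot\nab\psi$ cancel exactly between \eqref{kin} and $\mu$ times \eqref{pot}. Finally, $\int_\Om v\cdot\nab g(\psi)=0$, so
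\[
\ddt\mathcal C=\eps\int_\Om g'(\psi)\Delta\theta+\big[g'(\psi)-g'(\psi_0)\big]b'+g_\tau(\psi)-g_\tau(\psi_0)=O\big(\eps\|\Delta\theta\|+\eps N^{1/2}\big).
\]
Since $|\mathcal C|\lesssim N^{1/2}$, Young's inequality gives $K\ddt\mathcal C^2\le\frac14\mu\eps\|\Delta\theta\|^2+C\eps N$. Adding the three estimates proves \eqref{energy}.
\end{proof}

\section{Analysis of the resonant sublayer}
Since $v$ is divergence-free, its first Fourier mode has the form $\widehat v=(\phi',-ik\phi)$. Put $\zeta:=\phi''-k^2\phi$ and $L:=-\p_z^2+k^2-V$. Then
\begin{equation}\label{modes}
\|\phi\|_{H^1}+\|\wt\|_{H^1}\lesssim N^{1/2},\qquad \|\phi\|_{H^2}+\|\wt\|_{H^2}\lesssim D^{1/2}.
\end{equation}
Let $h:=\nab^\perp\theta$. The part of $(\nab^\perp\psi\cdot\nab)\nab^\perp\psi$ that is linear in $\theta$ equals $b\p_xh-(b'\p_x\theta,0)$. Its curl, taken as $\p_z$ of the first component minus $\p_x$ of the second, is $b\p_x(\Delta\theta+V\theta)$. The first modes of the flux equation and of the vorticity equation thus read
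\begin{align}
\p_t\wt-ikb\phi&=\eps(\wt''-k^2\wt)-\widehat{v\cdot\nab\theta},\label{eq flux}\\
\p_t\zeta+2ik\alpha\big[(b\phi')'-k^2b\phi\big]+ik\mu\,bL\wt&=\eps P(\zeta''-k^2\zeta)+\mathfrak n .\label{eq vort}
\end{align}
Here $\mathfrak n$ is the first mode of the curl of $\mu h\cdot\nab h-(v+2\alpha h)\cdot\nab v$. That vector field is the divergence of a tensor whose $L^1$ norm is $O(N)$. Hence, for every test function $f$,
\begin{equation}\label{nonlin}
\Big|\int f\,\widehat{v\cdot\nab\theta}\dz\Big|\lesssim\|f\|_{L^\infty}N,\qquad \Big|\int f\,\mathfrak n\dz\Big|\lesssim\|f\|_{W^{2,\infty}}N .
\end{equation}
We shall use twice the Taylor formula
\begin{equation}\label{taylor}
|f(z)-f(0)-zf'(0)|\le|z|^{3/2}\|f''\| .
\end{equation}

\subsection{Slow evolution of the reconnected flux}
Fix an even $\varrho\in C_c^\infty(-1,1)$ with $\int\varrho=1$ and $\int z^2\varrho=0$. For $0<r\le1$, put $\varrho_r(z):=r^{-1}\varrho(z/r)$ and $\Pi_r:=\int\wt\varrho_r\dz$.

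\begin{lem}\label{lem slow}
We have $|\Pi-\Pi_r|\lesssim(rN)^{1/2}$, and
\begin{align}
\Big|\ddt\Pi_r\Big|&\lesssim(r+\eps r^{-3/2})N^{1/2}+r^{-1}N,\label{slow1}\\
\Big|\ddt\Pi_r\Big|&\lesssim(r^{5/2}+\eps r^{-1/2})D^{1/2}+r^{-1}N .\label{slow2}
\end{align}
\end{lem}
\begin{proof}
The first claim follows from $|\wt(z)-\wt(0)|\le|z|^{1/2}\|\wt'\|$. Now test \eqref{eq flux} with $\varrho_r$. The nonlinear term is $O(r^{-1}N)$ by \eqref{nonlin}. The resistive term is bounded both by $C\eps\|\wt\|_{H^1}\|\varrho_r\|_{H^1}\lesssim\eps r^{-3/2}N^{1/2}$ and by $C\eps\|\wt\|_{H^2}\|\varrho_r\|\lesssim\eps r^{-1/2}D^{1/2}$.

It remains to bound $\int b\phi\varrho_r$. Since $|b|\lesssim|z|$, it is $O(r\|\phi\|_{L^\infty})=O(rN^{1/2})$. This proves \eqref{slow1}. On the other hand, $b$ is odd and $b=b'(0)z+O(z^3)$. Hence $\int b\varrho_r=0$ and $\int zb\varrho_r=O(r^4)$. By \eqref{taylor}, the same integral is $O(r^{5/2}\|\phi\|_{H^2})$. This proves \eqref{slow2}.
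\end{proof}

\subsection{The key estimate}
The next lemma says that, up to a time derivative, the reconnected flux is small compared with the dissipation.

\begin{lem}\label{lem key}
Let $\eps^{1/3}\le\ell\le1$. There is a function $Y\in C^1([0,1/\eps];\mathbb C)$ such that
\begin{equation}\label{key}
|Y|\lesssim\ell^{-1/2}D^{1/2},\qquad \Big|\ddt Y+ik\mu\Pi\Big|\lesssim\ell^{1/2}D^{1/2}+\ell^{-3}N .
\end{equation}
\end{lem}
\begin{proof}
\textit{Step 1: The test functions.} Let $\Gamma$ be the Green function of $L$ with pole at $0$, given by Lemma \ref{lem green}. Then $\Pi=\int\Gamma L\wt\dz$. Let $\chi$ be an even cutoff function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_\ell(z):=\chi(z/\ell)$ and
\[
\Xi:=\frac{(1-\chi_\ell)\Gamma}{b},\qquad \Upsilon:=\frac{(b\,\Xi')'}{b}-k^2\Xi,\qquad Y:=\int_\R\Xi\zeta+2\alpha\Upsilon\wt\dz .
\]
The functions $\Xi$ and $\Upsilon$ are odd and vanish for $|z|\le\ell$. For $i\le1$ and $j\le2$ they satisfy
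\[
|\p_\tau^i\p_z^j\Xi|\lesssim|z|^{-1-j}e^{-k|z|/2},\qquad |\p_\tau^i\Upsilon|\lesssim|z|^{-3}e^{-k|z|/2}.
\]
Consequently,
\begin{equation}\label{tests}
\|\p_\tau^i\Xi\|\lesssim\ell^{-1/2},\qquad \|\Xi''\|+\|\p_\tau^i\Upsilon\|\lesssim\ell^{-5/2},\qquad \|\Xi\|_{W^{2,\infty}}+\|\Upsilon\|_{L^\infty}\lesssim\ell^{-3}.
\end{equation}

\textit{Step 2: The size of $Y$.} By \eqref{modes} and \eqref{tests}, $|\int\Xi\zeta|\lesssim\ell^{-1/2}D^{1/2}$. For the other term we use two cancellations. First, $\int\Upsilon=0$ by parity. Second,
\[
\int z\Upsilon\dz=-\int(z/b)'\,b\,\Xi'\dz-k^2\int z\,\Xi\dz=O(1).
\]
Indeed, $z/b$ is smooth and even, so $|(z/b)'b|\lesssim z^2$. We also have $\int|z|^{3/2}|\Upsilon|\lesssim\ell^{-1/2}$. Hence \eqref{taylor} gives $|\int\Upsilon\wt|\lesssim\ell^{-1/2}\|\wt\|_{H^2}$. This proves the first bound in \eqref{key}.

\textit{Step 3: The derivative of $Y$.} Test \eqref{eq vort} with $\Xi$ and \eqref{eq flux} with $2\alpha\Upsilon$, and add the results. The terms containing $b\phi$ cancel, since
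\[
\int\Xi\big[(b\phi')'-k^2b\phi\big]\dz=\int b\phi\,\Upsilon\dz .
\]
We are left with
\begin{align*}
\ddt Y+ik\mu\int(1-\chi_\ell)\Gamma L\wt\dz
={}&\eps\int P(\Xi''-k^2\Xi)\zeta+2\alpha\Upsilon(\wt''-k^2\wt)+\p_\tau\Xi\,\zeta+2\alpha\p_\tau\Upsilon\,\wt\dz\\
&+\int\Xi\,\mathfrak n-2\alpha\Upsilon\,\widehat{v\cdot\nab\theta}\dz .
\end{align*}
By \eqref{modes}, \eqref{nonlin} and \eqref{tests}, the right side is $O(\eps\ell^{-5/2}D^{1/2}+\ell^{-3}N)$. Here $\eps\ell^{-5/2}\le\ell^{1/2}$. Finally, the integral on the left differs from $\Pi$ by
\[
\Big|\int\chi_\ell\Gamma L\wt\dz\Big|\lesssim\ell^{1/2}\|\wt\|_{H^2}\lesssim\ell^{1/2}D^{1/2}.\qedhere
\]
\end{proof}

\subsection{Decrease of the functional over one time step}
\begin{prop}\label{prop step}
There are $\ell_0\in(0,1)$ and $c_2,C_2>0$ with the following property. Suppose that $t_1\ge0$, $H(t_1)\le0$ and $A:=N(t_1)^{1/2}>0$. Suppose also that
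\[
\ell:=\max\{\eps^{1/3},A^{1/4}\}\le\ell_0,\qquad t_2:=t_1+\ell^{-1}\le\eps^{-1}.
\]
Then $N^{1/2}\le C_2A$ on $[t_1,t_2]$, and
\begin{equation}\label{step}
H(t_2)\le H(t_1)-c_2\,\eps A^2\ell^{-2}.
\end{equation}
\end{prop}
\begin{proof}
We decrease $\ell_0$ finitely many times, starting with $\ell_0^{7/2}\le A_1$.

\textit{Step 1: The size stays comparable to $A$.} Note that $A\le\ell^4<\ell^{7/2}$. Let $[t_1,t']$ be the largest subinterval of $[t_1,t_2]$ on which $N^{1/2}\le\ell^{7/2}$. Let $\bar A$ be the maximum of $N^{1/2}$ on it. We apply \eqref{slow1} with $r=\ell^{6/5}$. Since $\eps\le\ell^3$, we get for $t\in[t_1,t']$
\begin{equation}\label{frozen}
|\Pi(t)-\Pi(t_1)|\lesssim\Big[r^{1/2}+\ell^{-1}\big(r+\ell^3r^{-3/2}+\ell^{7/2}r^{-1}\big)\Big]\bar A\lesssim\ell^{1/5}\bar A .
\end{equation}
By \eqref{energy}, $H(t)\le C_0\eps\ell^{-1}\bar A^2\le C_0\ell^2\bar A^2$. Hence \eqref{coer} and $|\Pi(t_1)|\lesssim A$ give
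\[
\bar A^2\le CA^2+C\ell^{2/5}\bar A^2 .
\]
For small $\ell_0$ we conclude that $\bar A\le C_2A\le C_2\ell^4<\ell^{7/2}$. By continuity, $t'=t_2$.

\textit{Step 2: The dissipation is large.} Since $H(t_1)\le0$, \eqref{coer} gives $|\Pi(t_1)|\ge cA$. Choose $w\in C_c^\infty(t_1,t_2)$ with $\int w=1$, $0\le w\lesssim\ell$ and $|\p_tw|\lesssim\ell^2$. By \eqref{frozen}, $|\int w\Pi\dt|\ge cA/2$ when $\ell_0$ is small. Now multiply the second estimate of \eqref{key} by $w$, integrate by parts in time, and use the first estimate of \eqref{key}. This gives
\[
A\lesssim\Big|\int w\Pi\dt\Big|\lesssim\ell^{3/2}\int_{t_1}^{t_2}D^{1/2}\dt+\ell^{-3}A^2\le\ell\Big(\int_{t_1}^{t_2}D\dt\Big)^{1/2}+\ell A .
\]
The last term is absorbed by the left side, so $\int_{t_1}^{t_2}D\dt\ge cA^2\ell^{-2}$.

\textit{Step 3: Conclusion.} Integrating \eqref{energy}, we obtain
\[
H(t_2)-H(t_1)\le-c\,\eps A^2\ell^{-2}+C\eps A^2\ell^{-1}.
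\]
This implies \eqref{step} for small $\ell_0$.
\end{proof}

\section{Instability and the vanishing resistivity limit}
\subsection{Growth to order one: proof of Theorem \ref{thm inst}}
We first fix a small threshold $A_*$, then $c_*$, and then $S_*$. We require $A_*\le\ell_0^4$, $C_2A_*\le A_1$, $C_1A_*^2\le1$ and $\eps^{1/3}\le\min\{\ell_0,\frac12\}$. For the data \eqref{data} we have $\bar\theta=0$ and $\theta_{\pm1}=\frac a2f_*$. By \eqref{fstar} and \eqref{expand}, if $c_*$ is small then
\[
H(0)\le-ca^2,\qquad N(0)^{1/2}\le A_* .
\]

\textit{Step 1: The iteration.} Put $T_0=0$. Given $T_n$, let
\[
A_n':=N(T_n)^{1/2},\qquad y_n:=-H(T_n),\qquad \ell_n':=\max\{\eps^{1/3},(A_n')^{1/4}\}.
\]
As long as $A_n'\le A_*$ and $\eps T_n\le\frac12$, we define $T_{n+1}:=T_n+1/\ell_n'$. In the variable $\tau$, this step has length $d_n:=\eps/\ell_n'\le\eps^{2/3}$. In particular, $T_{n+1}\le1/\eps$. Each step has length at least $1$ in the variable $t$, so the iteration stops after finitely many steps.

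By induction, $y_n>0$ and Proposition \ref{prop step} applies at every step. Using also $y_n\le C_1(A_n')^2$, we get
\begin{equation}\label{rec}
y_{n+1}-y_n\ge c_2d_n\min\{\eps^{-1/3}(A_n')^2,(A_n')^{7/4}\}\ge c\,d_n\min\{\eps^{-1/3}y_n,\ y_n^{7/8}\}.
\end{equation}

\textit{Step 2: The total time.} The sequence $y_n$ increases. Fix an integer $j$ and consider the steps that start with $y_n\in[2^{-j-1},2^{-j})$. Apart from the last of them, their increments of $y$ add up to at most $2^{-j-1}$. By \eqref{rec}, the total length of all these steps is therefore at most
\[
C(\eps^{1/3}+2^{-j/8})+\eps^{2/3}.
\]
At the start of any step we have $ca^2\le y_n\le C_1A_*^2\le1$. So only $O(1+|\log a|)$ values of $j$ occur, and they all satisfy $2^{-j}\lesssim A_*^2$. It follows that
\[
\sum_nd_n\le CA_*^{1/4}+C\eps^{1/3}(1+|\log a|)\le C\big(A_*^{1/4}+\eps^{1/3}+c_*\big).
\]
We make the right side at most $\frac12$ by our choice of $A_*$, $c_*$ and $S_*$. The iteration therefore does not stop for lack of time. It stops at an index $n\ge1$ with $A:=A_n'>A_*$. By Proposition \ref{prop step}, $A\le C_2A_*$ and $H(T_n)<0$. Hence \eqref{coer} gives
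\begin{equation}\label{big}
|\Pi(T_n)|\ge cA\ge cA_* .
\end{equation}
Since $B_3=-\beta\p_x\theta$, we have $\sup_x|B_3(x,0)|\ge\beta k|\Pi|$. We also have $\mathcal E\gtrsim|\Pi|^2$. Thus \eqref{big} gives the first two bounds in \eqref{concl}, after $c_*$ is decreased.

\textit{Step 3: Magnetic islands.} At the time $T_n$, put $\omega(x):=\|\p_z\theta(x,\cdot)\|_{L^2(\R)}$. Then
\[
\psi(x,z)-\psi(x,0)\ge c\min\{z^2,|z|\}-|z|^{1/2}\omega(x)\ge-C\big(\omega(x)^{4/3}+\omega(x)^2\big).
\]
Hence $0\le\psi(x,0)-\mathfrak m(x)\le C(\omega^{4/3}+\omega^2)$. The first Fourier coefficient of $\psi(\cdot,0)$ is $\Pi$, and $\int\omega^2\,\mathrm dx\le A^2\le1$. By H\"older's inequality,
\[
|\widehat{\mathfrak m}-\Pi|\le CA^{4/3}.
\]
If $A_*$ was chosen small enough, then \eqref{big} yields $\Phi\ge|\widehat{\mathfrak m}|\ge cA_*/2$. This completes the proof. \qed

\subsection{The matching upper bound: proof of Theorem \ref{thm sharp}}
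Take $r=\eps^{1/3}$ and set $F:=H+2C_1|\Pi_r|^2$. We work on the largest interval $[0,t']\subset[0,1/\eps]$ on which $N\le\eps^2$. This interval is nontrivial when $S_*$ and $C_*$ are large. By \eqref{coer} and Lemma \ref{lem slow},
\[
c_1N\le H+C_1|\Pi|^2\le F+CrN .
\]
Thus $cN\le F\le CN$ for small $\eps$. By \eqref{energy} and \eqref{slow2},
\[
\ddt F\le-c_0\eps D+C_0\eps N+CN^{1/2}\big(\eps^{5/6}D^{1/2}+\eps^{-1/3}N\big)\le C\eps^{2/3}N\le C\eps^{2/3}F .
\]
In the second inequality we used Young's inequality and $N^{1/2}\le\eps$. Gr\"onwall's lemma gives
\[
N(t)\le Ca^2\exp(C\eps^{-1/3})\qquad\text{on }[0,t'].
\]
Let $C_*$ be large and $a\le\exp(-C_*\eps^{-1/3})$. Then this bound implies $N\le\eps^2/2$, so that $t'=1/\eps$. It also implies $\mathcal E\le CN\le a$. \qed

\subsection{Proof of Corollary \ref{cor main}}
By Remark \ref{rmk all}, assumption \eqref{hyp} holds with $P=1$. We return to the original variables. Put
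\[
a:=\eta^{M+m+1},\qquad S_0:=\big(c_*^{-1}|\log a|\big)^3 .
\]
Since $\eta S_0\to0$, for small $\eta$ there is an integer $n$ such that $\delta:=k/n$ satisfies $S_0\le\beta\delta/\eta\le2S_0$. Let $t_0:=\delta^2/\eta$. Then $S\ge S_0$, so $a\ge\exp(-c_*S^{1/3})$, and
\[
t_0=\eta S^2/\beta^2=O(\eta|\log\eta|^6).
\]
At the time $t_0$ the perturbation is $a$ times a fixed smooth function of $(x_1/\delta,x_3/\delta)$, and its period in $x_1$ is $2\pi/n$. For small $\eta$ we have $\eta\le\delta\le1$. The $C^m$ norm of the perturbation is then at most $C_ma\delta^{-m}\le\eta^M$. Theorem \ref{thm inst} applies and gives the result, because $B_3^\eta=0$. \qed

\appendix
\section{Two preliminary lemmas}
\begin{lem}[Weighted bounds]\label{lem weight}
Let $f(\tau,\cdot)$, $\tau\in[1,2]$, be a bounded family of Schwartz functions, and let $j\ge0$ be an integer. If $N\le1$, then
\[
\int_\Om\sup_{0\le\vartheta\le1}|f(\tau,\psi_0+\vartheta\theta)|\,|\theta|^j\le C_{f,j}N^{j/2}.
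\]
\end{lem}
\begin{proof}
Write $\langle y\rangle=(1+y^2)^{1/2}$ and put $J=j+3$. Since $\psi_0\ge|z|$, we have $\langle z\rangle\lesssim\langle\psi_0+\vartheta\theta\rangle\langle\theta\rangle$. The integrand is thus at most $C\langle z\rangle^{-J}(|\theta|^j+|\theta|^{j+J})$. Next,
\[
|\bar\theta(z)|\lesssim\langle z\rangle^{1/2}N^{1/2},\qquad \|\theta-\bar\theta\|_{L^p(\Om)}\le C_p\|\nab\theta\|\quad(2\le p<\infty),
\]
by the Poincar\'e inequality in $x$ and the Sobolev embedding. For $0\le p\le j+J$ we have $J-p/2>1$. Therefore $\int_\Om\langle z\rangle^{-J}|\theta|^p\le CN^{p/2}$ for these $p$; when $p<2$, use H\"older's inequality. The lemma follows.
\end{proof}

\begin{lem}[The Green function]\label{lem green}
For $\tau\in[1,2]$ there is an even real function $\Gamma(\tau,\cdot)\in H^1(\R)$ such that $\int\Gamma Lf\dz=f(0)$ for all $f\in H^2(\R)$. It is smooth for $z\ne0$, and there $|\p_\tau^i\p_z^j\Gamma|\lesssim e^{-k|z|}$ for $i\le1$ and $j\le2$.
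\end{lem}
\begin{proof}
By \eqref{ground}, the form of $-\p_z^2-V$ is nonnegative on a subspace of $H^1$ of codimension one. So $-\lambda/\tau$ is the only negative point of its spectrum. The spectrum of $L$ therefore lies in $\{k^2-\lambda/\tau\}\cup[k^2,\infty)$, and $k^2-\lambda/\tau\le-k^2/2$. Hence $L:H^1\to H^{-1}$ is invertible, uniformly in $\tau$.

Let $\Gamma$ be the image of the Dirac mass at $0$ under $L^{-1}$. It is real and even. Both $\Gamma$ and $\Gamma_\tau=L^{-1}(V_\tau\Gamma)$ are bounded in $H^1$. With $E(z):=e^{-k|z|}/(2k)$, we have
\[
\Gamma=E+E*(V\Gamma),\qquad \Gamma_\tau=E*(V\Gamma_\tau+V_\tau\Gamma).
\]
The Gaussian decay of $V$ and $V_\tau$ gives the stated bounds for $j\le1$. The equation $\Gamma''=(k^2-V)\Gamma$, valid for $z\ne0$, gives the smoothness and the bounds for $j=2$.
\end{proof}

\end{document}
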